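# Polynomial intrinsic dimension scaling for optimal transport

Claude

*Autonomous unpublished manuscript*

**Abstract.** General statistical guarantees for optimal transport, with or without entropic regularization, require a sample size exponential in the intrinsic dimension of the data. We prove that polynomially many samples suffice for all log-concave distributions. At relative accuracy $\delta$, the Brenier map and the entropic maps, plans and values can be estimated from $d^{\mathrm{poly}(1/\delta)}$ samples, where $d$ is an intrinsic dimension. No regularity of the densities or of the map is assumed. Plug-in estimators, in contrast, need $e^{\Omega(d)}$ samples even for Gaussians. For well-conditioned log-concave distributions we determine the minimax rate for the Brenier map and the transport cost: it is $d(\log d/\log n)^3$ throughout the range $d\le n\le\exp(d^{1/3})$. The proofs use a new stability inequality, free of both the dimension and the regularization, and the recent solution of the slicing problem.

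## 1 Introduction

Optimal transport (OT) compares two probability distributions through the cheapest way of moving one onto the other. For distributions $\mu,\nu$ on $\mathbb R^D$ with finite second moments, and $\varepsilon\ge0$, let
$$S_\varepsilon(\mu,\nu):=\min_{\pi\in\Pi(\mu,\nu)}\int|x-y|^2\,d\pi+\varepsilon\,\mathrm{KL}(\pi\,\|\,\mu\otimes\nu),\tag{1}$$
where $\Pi(\mu,\nu)$ is the set of couplings. Then $S_0=W_2^2$. If $\mu$ has a density, the minimizer at $\varepsilon=0$ is induced by the gradient $T_0$ of a convex function, the Brenier map.

**Entropic optimal transport.** For $\varepsilon>0$, problem (1) has a unique minimizer $\pi_\varepsilon$. We write $\pi_\varepsilon^x$ for the conditional law of $y$ given $x$, and $T_\varepsilon(x)$ for its mean, the entropic map. We also set $\pi_0^x=\delta_{T_0(x)}$.

### 1.1 Statistical aspects of (entropic) OT

Suppose we observe $n$ independent samples from each of $\mu$ and $\nu$, with empirical measures $\hat\mu,\hat\nu$. In dimension $d$, un-regularized values and maps are typically estimated at rates such as $n^{-2/d}$ [HR21, NR22, MN24]. Stromme showed that with regularization, only the simpler of the two marginals matters, and only at one scale.

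**Theorem 1** ([Str23]). *Replace $|x-y|^2$ in (1) by an $L$-Lipschitz cost bounded by $1$, and let $\mathcal N(\mu,r)$ be the covering number of the support of $\mu$ at scale $r$. Then*
$$\mathbb E|S_\varepsilon(\hat\mu,\hat\nu)-S_\varepsilon(\mu,\nu)|\lesssim(1+\varepsilon)\sqrt{\frac{\mathcal N(\mu,\varepsilon/L)\wedge\mathcal N(\nu,\varepsilon/L)}{n}}.$$

This is called minimum intrinsic dimension (MID) scaling.

### 1.2 The cost of the intrinsic dimension

MID scaling replaces the ambient dimension by an intrinsic dimension $d$. But covering numbers are exponential in $d$, so the required sample size is out of reach once $d$ is a few dozen.

It is not clear that this is necessary. For distributions with covariance of order the identity, values and squared norms of maps are of order $d$, so relative accuracy $\delta$ means error $\delta d$. Minimax lower bounds for regular distributions fix $d$ and let $n\to\infty$, with constants depending on $d$. They leave open the following question:

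> *For natural nonparametric classes of distributions, does estimating optimal transport to a fixed relative accuracy require a sample size exponential in the intrinsic dimension?*

**Contributions.** We answer the question for the class of all log-concave distributions, which includes the uniform distribution on every convex body.

> ***Polynomial scaling:*** *for log-concave marginals, OT maps, plans and values can be estimated to any fixed relative accuracy, at all levels of regularization at once, from a number of samples polynomial in the intrinsic dimension.*

Theorem 2 proves this for maps and plans, and Theorem 3 for values. Theorem 6 gives matching upper and lower bounds for well-conditioned marginals, where the sample complexity is $d^{\Theta(\delta^{-1/3})}$. Three ingredients may be useful elsewhere:

1. a stability inequality for OT plans with a universal constant (Theorem 8);
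2. a polynomial-sample estimator of log-concave densities (Theorem 11);
3. an approximation of isotropic log-concave measures by well-conditioned ones (Proposition 12).

Our results concern sample complexity only. The estimators search over a large finite set and are not computationally efficient.

**Organization of the paper.** Section 2 gives definitions and the results we quote. Section 3 states the main results, and section 4 proves the preliminary ones. Section 5 treats general log-concave marginals, and section 6 proves the sharp rates. One convex-geometric lemma is deferred to Appendix A.

**Related work.** Adaptation to the simpler marginal was proved for un-regularized OT in [HSM24], for entropic OT in [Str23, GH24], and for general regularizers in [GNS26]. The dimension-free bounds of [RS25] are exponential in the ratio of the cost to $\varepsilon$, which is of order $d/\varepsilon$ here. All of these works study plug-in estimators, which cannot achieve polynomial scaling (Example 4). The curse of dimensionality can also be avoided by assuming that the potential lies in a small function class [DNP25a, PI25]. We assume nothing about the potential, and we know of no earlier subexponential bound for log-concave, or even well-conditioned, marginals.

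Learning through low-degree Hermite approximation is a classical idea [KOS08]. The closest work in this direction is that of Bizeul and Klartag [BK25], who study entropy and regression for Lipschitz functions under log-concave measures at subexponential sample sizes. The transfer of spectral information along Caffarelli's contraction is due to E. Milman [Mil18]. The choice of loss matters: in total variation, even convex bodies cannot be learned from polynomially many samples [GR09].

Theorem 8 extends an inequality of Kolesnikov [Kol13], who treats $\varepsilon=0$ with a fixed target. Stability bounds for entropic OT in terms of Wasserstein distances appear in [EN22, CCGT24, DNP25b]. Proposition 12 relies on the work of Guan [Gua24] and of Klartag and Lehec [KL25].

**Notation.** We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm of a linear or multilinear map, and $\|\cdot\|_{\rm HS}$ for the Hilbert–Schmidt norm. For $A\succ0$, put $|y|_A^2=\langle y,Ay\rangle$, and let $W_{2,A}$ be the Wasserstein distance for this norm. The standard Gaussian measure is $\gamma_d$, and $Z$ is a standard Gaussian vector independent of everything else. Differential entropy is $h$, and mutual information is $I(\cdot\,;\cdot)$. The constants $c,C>0$ may change from line to line. They are universal, except in section 6, where they may depend on $\kappa$.

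## 2 Assumptions and background

### 2.1 Log-concave measures

A probability measure $\mu$ on $\mathbb R^D$ is log-concave if it has a density $e^{-V}$ on the affine hull of its support, with $V$ convex and possibly taking the value $+\infty$. Its intrinsic dimension $d_\mu$ is the dimension of that hull, and we assume $d_\mu,d_\nu\ge1$. Its covariance is $\Sigma_\mu$, and $\Sigma_\mu^{-1}$ is taken on the direction space of the hull. We call $\mu$ isotropic if it is centered and $\Sigma_\mu=I$.

The measure is $A$-strongly log-concave if $V-\frac12|\cdot|_A^2$ is convex. When $A=tI$ we say $t$-strongly log-concave. For $\kappa>1$, the well-conditioned class is
$$\mathcal P_\kappa:=\Big\{\mu=e^{-V}\text{ on }\mathbb R^d:\ V\in C^{1,1},\ I\preceq\nabla^2V\preceq\kappa I,\ \int|x|^2d\mu\le2d\Big\}.$$

We quote five facts.

**(F1)** Talagrand's inequality [OV00]. If $\rho$ is $A$-strongly log-concave, then $W_{2,A}^2(\rho',\rho)\le2\,\mathrm{KL}(\rho'\|\rho)$ for all $\rho'$.

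**(F2)** Caffarelli's theorem [Caf00, CP23]. If $\nabla^2V\preceq\Lambda I$ and $\rho$ is $t$-strongly log-concave, then the Brenier map from $e^{-V}$ to $\rho$ is $\sqrt{\Lambda/t}$-Lipschitz. In particular, a $1$-strongly log-concave measure is a $1$-Lipschitz image of $\gamma_d$. It therefore satisfies the Gaussian Poincaré and concentration inequalities.

**(F3)** The slicing theorem [KL25]. A log-concave density on $\mathbb R^k$ with covariance $\Sigma$ is bounded by $C^k(\det\Sigma)^{-1/2}$.

**(F4)** Guan's bound [Gua24], see also [KL25]. Let $X$ be isotropic, log-concave and compactly supported in $\mathbb R^d$, and put $A_s=\mathrm{Cov}(X\mid\sqrt sX+Z)$. Then $\mathbb E\operatorname{tr}A_s^2\le Cd$ for all $s>0$.

**(F5)** Concentration of information [FMW16]. If $\rho=e^{-U}$ is log-concave on $\mathbb R^d$ and $\lambda\ge0$, then $\log\int e^{\lambda(h(\rho)-U)}d\rho\le d(\lambda-\log(1+\lambda))\le d\lambda^2/2$.

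### 2.2 Background on entropic OT

**Optimal plans.** For $\varepsilon>0$, a coupling of measures with finite second moments solves (1) if and only if its density with respect to their product has the form
$$a(x)\,b(y)\,e^{2\langle x,y\rangle/\varepsilon}\tag{2}$$
for positive measurable $a,b$ [Nut21]. Such a coupling has finite mutual information.

**Values.** The cost of the independent coupling is a second moment, which can be estimated by averaging. We subtract it and study
$$\Gamma_\varepsilon(\mu,\nu):=\int|x-y|^2d(\mu\otimes\nu)-S_\varepsilon(\mu,\nu)=\max\big\{2\,\mathbb E\langle X-\mathbb EX,Y\rangle-\varepsilon I(X;Y)\big\},$$
where the maximum is over $X\sim\mu$, $Y\sim\nu$. Passing $Y$ through the kernel of an optimal coupling of $\nu$ and $\nu'$ does not increase $I(X;Y)$, as observed in [EN22]. Hence
$$|\Gamma_\varepsilon(\mu,\nu)-\Gamma_\varepsilon(\mu,\nu')|\le2\sqrt{\operatorname{tr}\Sigma_\mu}\;W_2(\nu,\nu'),\tag{3}$$
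and symmetrically in the first argument.

**Displacement convexity.** Let $Y_0,Y_1$ have densities and finite second moments, and put $\bar Y=(Y_0+Y_1)/2$. Suppose either that $(Y_0,Y_1)$ is an optimal coupling for $W_{2,A}$, or that $Y_i=\nabla\varphi_i(X)$ with $\varphi_i$ convex and $X$ square-integrable with a density. Then $h(\bar Y)\ge\frac12h(Y_0)+\frac12h(Y_1)$ [AGS08, §9.3]. Adding the potential energy, we obtain for every $A$-strongly log-concave $\rho$
$$\mathrm{KL}(\bar Y\|\rho)+\tfrac18\mathbb E|Y_0-Y_1|_A^2\le\tfrac12\mathrm{KL}(Y_0\|\rho)+\tfrac12\mathrm{KL}(Y_1\|\rho).\tag{4}$$

## 3 Main results

### 3.1 Polynomial scaling for log-concave marginals

We measure errors of maps in the norm $|\cdot|_{\Sigma_\nu^{-1}}$. In this norm the variance of $\nu$ is exactly $d_\nu$, so $\delta$ below is a relative error.

**Theorem 2** (Maps and plans). *There is a universal constant $C$ with the following property. Let $\mu,\nu$ be log-concave on $\mathbb R^D$, let $\delta\in(0,\frac12]$, and suppose*
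$$n\ge(d_\nu+1)^{\delta^{-C}}.$$
*There are kernels $\tilde\pi_\varepsilon^x$ with means $\tilde T_\varepsilon(x)$, depending only on the samples and on $\delta$, such that with probability at least $1-n^{-1/4}$, for all $\varepsilon>0$,*
$$\int|\tilde T_\varepsilon-T_\varepsilon|^2_{\Sigma_\nu^{-1}}\,d\mu\le\int W^2_{2,\Sigma_\nu^{-1}}(\tilde\pi_\varepsilon^x,\pi_\varepsilon^x)\,d\mu(x)\le\delta\,d_\nu.$$
*If $\mu$ has a density on $\mathbb R^D$, this also holds for $\varepsilon=0$, that is, for the Brenier map.*

The sample size does not involve $D$, $\varepsilon$, or any condition number. The map $T_0$ need not be Lipschitz.

**Theorem 3** (Values). *Let $\mu,\nu$ be log-concave on $\mathbb R^D$, let $d=d_\mu\wedge d_\nu$ and $\delta\in(0,\frac12]$, and suppose $n\ge(d+1)^{\delta^{-C}}$. There are estimators $\tilde\Gamma_\varepsilon$ such that, with probability at least $1-n^{-1/4}$,*
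$$\sup_{\varepsilon\ge0}|\tilde\Gamma_\varepsilon-\Gamma_\varepsilon(\mu,\nu)|\le\delta\,d\,\sqrt{\|\Sigma_\mu\|\,\|\Sigma_\nu\|}.$$

As in MID scaling, only the smaller dimension appears. The next two examples show that both a new estimator and an assumption on each marginal are needed.

**Example 4** (Plug-in estimators). Let $\mu=\nu=\gamma_d$ and fix $\varepsilon\ge0$. The problem tensorizes, so $\Gamma_\varepsilon(\mu,\nu)=g_\varepsilon d$ and $T_\varepsilon(x)=\rho_\varepsilon x$, with $g_\varepsilon,\rho_\varepsilon>0$ independent of $d$. For every $\varepsilon'\ge0$ we have $\Gamma_{\varepsilon'}(\hat\mu,\hat\nu)\le4\max_{i,j}|\langle x_i,y_j\rangle|$. This maximum has mean $O(\sqrt{d\log n})$ for $2\le n\le e^d$. Likewise, any map $\hat T$ with values in the convex hull of the $y_j$ has $\mathbb E\int\langle x,\hat T(x)\rangle d\mu=O(\sqrt{d\log n})$. So these estimators need $e^{\Omega(d)}$ samples, however they are tuned.

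**Example 5** (One arbitrary marginal). Let $\mu=\gamma_d$, and let $\nu$ be uniform on $n^3$ independent Gaussian points. Then $\mathbb E\,\Gamma_\varepsilon(\mu,\nu)=O(\sqrt{d\log n})$. With probability at least $1-1/n$, the $n$ draws from $\nu$ are distinct, and in that case they are distributed as a sample from $\gamma_d$. So no estimator succeeds for all $\nu$ when $\log n=o(d)$. Random supports are used in a similar way in [NR22].

### 3.2 Sharp rates for well-conditioned marginals

**Theorem 6** (Minimax rate). *Fix $\kappa>1$. Let $d\ge d_0(\kappa)$ and $d\le n\le\exp(d^{1/3})$. Up to constants depending only on $\kappa$, each of the minimax risks*
$$\inf_{\tilde T}\sup_{\mu,\nu\in\mathcal P_\kappa}\mathbb E\|\tilde T-T_0\|^2_{L^2(\mu)},\qquad\inf_{\tilde S}\sup_{\mu,\nu\in\mathcal P_\kappa}\mathbb E|\tilde S-W_2^2(\mu,\nu)|,\qquad\inf_{\tilde\nu}\sup_{\nu\in\mathcal P_\kappa}\mathbb E\,W_2^2(\tilde\nu,\nu)$$
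*is equal to*
$$d\,\Big(\frac{\log d}{\log n}\Big)^3.$$

**Remarks on tightness.** For small fixed $\delta$ and large $d$, Theorem 6 says that error $\delta d$ requires $d^{\Theta(\delta^{-1/3})}$ samples. The lower bound holds with constant probability, so the degree of the polynomial in Theorem 2 must grow as a power of $1/\delta$. We do not determine the best power for general log-concave marginals. The one given by our proof is large.

### 3.3 Curved supports

For values, polynomial scaling extends to a common form of the manifold hypothesis, in which the data are a Lipschitz function of a Gaussian latent variable.

**Proposition 7.** *Let $\mu,\nu$ be images of $\gamma_d$ under unknown $1$-Lipschitz maps $\mathbb R^d\to\mathbb R^D$, with means of norm at most $\sqrt d$. Define $S_\varepsilon$ with a cost that is $L$-Lipschitz in each variable on $\mathbb R^D$. If $\delta\in(0,1]$ and $n\ge D(d+1)^{C/\delta^2}$, there are estimators with*
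$$\mathbb E\sup_{\varepsilon\ge0}|\tilde S_\varepsilon-S_\varepsilon(\mu,\nu)|\le\delta L\sqrt d.$$

## 4 Preliminary results

### 4.1 A universal stability inequality

The next theorem reduces the estimation of plans to density estimation. Only the approximating target has to be strongly log-concave.

**Theorem 8.** *Let $\mu,\nu,\tilde\mu,\tilde\nu$ be probability measures on $\mathbb R^d$ with finite second moments, and suppose $\tilde\nu$ has an $A$-strongly log-concave density on $\mathbb R^d$. Let $\varepsilon\ge0$. If $\varepsilon=0$, assume that $\tilde\mu$ has a density. Let $\tilde\pi_\varepsilon$ be the optimal plan for $(\tilde\mu,\tilde\nu)$. Then, whenever the right side is finite,*
$$\int W_{2,A}^2(\pi_\varepsilon^x,\tilde\pi_\varepsilon^x)\,d\mu(x)\le4\,\mathrm{KL}(\mu\|\tilde\mu)+4\,\mathrm{KL}(\nu\|\tilde\nu).$$

Equality holds when $\varepsilon=0$, $A=I$, $\tilde\mu=\tilde\nu=\gamma_d$, and $\mu,\nu$ are opposite translates of $\gamma_d$.

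*Proof.* Since $\mu\ll\tilde\mu$, the kernel $\tilde\pi_\varepsilon^x$ is defined for $\mu$-almost every $x$. Let $X\sim\mu$. Given $X=x$, draw $(Y_0,Y_1)$ from a $W_{2,A}$-optimal coupling of $\pi_\varepsilon^x$ and $\tilde\pi_\varepsilon^x$. Let $\nu_i$ be the law of $Y_i$. Then $\nu_0=\nu$, and $\mathrm{KL}(\nu_1\|\tilde\nu)\le\mathrm{KL}(\mu\|\tilde\mu)$ by data processing. By (F1), $\nu_1$ has a finite second moment. It suffices to prove
$$\mathbb E|Y_0-Y_1|_A^2\le4\,\mathrm{KL}(\nu_0\|\tilde\nu)+4\,\mathrm{KL}(\nu_1\|\tilde\nu).\tag{5}$$

If $\varepsilon=0$, both $Y_i$ are gradients of convex functions evaluated at $X$, so (5) follows from (4).

Let $\varepsilon>0$. The law of $(X,Y_i)$ has a density $p_i(x,y)=a_i(x)b_i(y)e^{2\langle x,y\rangle/\varepsilon}$ with respect to $\mu\otimes\nu_i$. For $i=1$, this follows by dividing the density of $\tilde\pi_\varepsilon$ by $d\nu_1/d\tilde\nu$. In particular, $I(X;Y_i)$ is finite. Apply (4) conditionally on $X$ and integrate. By the chain rule,
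$$I(X;\bar Y)+\mathrm{KL}(\bar Y\|\tilde\nu)+\tfrac18\mathbb E|Y_0-Y_1|_A^2\le\tfrac12\sum_{i=0,1}\big(I(X;Y_i)+\mathrm{KL}(\nu_i\|\tilde\nu)\big).$$
So (5) follows once we show that $I(X;\bar Y)\ge\frac12I(X;Y_0)+\frac12I(X;Y_1)$.

Define
$$z(y)=\int\sqrt{a_0a_1}(x)\,e^{2\langle x,y\rangle/\varepsilon}d\mu(x),\qquad p(x,y)=\frac{\sqrt{a_0a_1}(x)\,e^{2\langle x,y\rangle/\varepsilon}}{z(y)}.$$
By Cauchy–Schwarz and the marginal constraints, almost surely
$$\sqrt{b_0(Y_0)b_1(Y_1)}\;z(\bar Y)=\int\sqrt{p_0(x,Y_0)\,p_1(x,Y_1)}\,d\mu(x)\le1.$$
Thus $p$ is a probability density with respect to the product of the laws of $X$ and $\bar Y$, and
$$p(X,\bar Y)\ge\sqrt{p_0(X,Y_0)\,p_1(X,Y_1)}.$$
Gibbs' inequality gives $I(X;\bar Y)\ge\mathbb E\log p(X,\bar Y)\ge\frac12I(X;Y_0)+\frac12I(X;Y_1)$. ∎

### 4.2 Sobolev balls and selection

The next two lemmas are standard.

**Lemma 9.** *Let $\rho$ be $1$-strongly log-concave with a density on $\mathbb R^d$, and let $k\ge1$ be an integer. The set of Lipschitz maps $v:\mathbb R^d\to\mathbb R^D$ with $\int(|v|^2+\|\nabla v\|_{\rm HS}^2)\,d\rho\le r^2$ can be partitioned into at most $\exp(CD(d+1)^k\log(k+1))$ cells of $L^2(\rho)$-diameter at most $4r/\sqrt k$.*

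*Proof.* By (F2), $\rho=\Phi_\#\gamma_d$ with $\Phi$ $1$-Lipschitz. Composition with $\Phi$ preserves $L^2$ distances and does not increase the Sobolev norm, so we may take $\rho=\gamma_d$. The Hermite components of $v$ of degree above $k$ have total norm at most $r/\sqrt k$. The remaining part lies in a ball of radius $r$ in a space of dimension $N=D\binom{d+k}{k}\le D(d+1)^k$. That ball is covered by $(3\sqrt k)^N$ balls of radius $r/\sqrt k$. ∎

**Lemma 10** (after [Yat85]). *Let $\mu_1,\dots,\mu_M$ have finite first moments. There is an index $\hat\jmath$, computed from $n$ samples of $\mu$, such that whenever $\mu$ is a $1$-Lipschitz image of a standard Gaussian,*
$$\big(\mathbb E\,W_1^2(\mu_{\hat\jmath},\mu)\big)^{1/2}\le3\min_jW_1(\mu_j,\mu)+C\sqrt{\log(2M)/n}.$$

*Proof.* Choose $1$-Lipschitz functions $f_{ij}$ with $\int f_{ij}\,d(\mu_i-\mu_j)=W_1(\mu_i,\mu_j)$. Put $\|\sigma\|_*=\max_{i,j}|\int f_{ij}\,d\sigma|$, and let $\hat\jmath$ minimize $\|\mu_j-\hat\mu\|_*$. For every $j$,
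$$W_1(\mu_{\hat\jmath},\mu_j)=\|\mu_{\hat\jmath}-\mu_j\|_*\le2\|\mu_j-\hat\mu\|_*\le2W_1(\mu_j,\mu)+2\|\hat\mu-\mu\|_*.$$
The last norm is a maximum of $M^2$ sub-Gaussian variables with variance proxy $1/n$. ∎

*Proof of Proposition 7.* By the Poincaré inequality, the generating maps satisfy the hypothesis of Lemma 9 with $\rho=\gamma_d$ and $r^2=3d$. Take $k=\lceil C/\delta^2\rceil$, pick one map in each cell, and push $\gamma_d$ forward. Lemma 10 then gives $\tilde\mu,\tilde\nu$ whose expected $W_1$ errors are at most $\delta\sqrt d/2$. By the argument for (3), $S_\varepsilon$ is $L$-Lipschitz for $W_1$ in each marginal. Take $\tilde S_\varepsilon=S_\varepsilon(\tilde\mu,\tilde\nu)$. ∎

## 5 Proofs of polynomial scaling

### 5.1 Proof of the main theorems and overview

To use Theorem 8, we need a $t$-strongly log-concave estimate of the target whose KL error is much smaller than $td$. The true target need not be strongly log-concave at all. The following theorem provides such an estimate, and what matters is that the exponent $4/3$ exceeds $1$.

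**Theorem 11** (Density estimation). *Let $t\in(0,\frac12]$ and $n\ge(d+1)^{t^{-C}}$. There is an estimator $\tilde\mu$ such that, for every log-concave density $\mu$ on $\mathbb R^d$, with probability at least $1-n^{-1/3}$,*
$$\tilde\mu\text{ is }\tfrac t2\Sigma_\mu^{-1}\text{-strongly log-concave}\qquad\text{and}\qquad\mathrm{KL}(\mu\|\tilde\mu)\le Ct^{4/3}d.$$

It rests on a structure theorem.

**Proposition 12.** *For every isotropic log-concave $\mu$ on $\mathbb R^d$ and every $t\in(0,1]$, there is a smooth density $q=e^{-V}$ with*
$$tI\preceq\nabla^2V\preceq Ct^{-12}I,\qquad\mathrm{KL}(\mu\|q)\le Ct^{4/3}d,\qquad W_2^2(\mu,q)\le Ct^{1/3}d.$$

We first deduce the main theorems.

*Proof of Theorem 2.* Almost surely, the samples from $\nu$ span the affine hull of its support. After a translation, this hull is a linear subspace $E$ of dimension $d_\nu$. Let $P$ be the orthogonal projection onto $E$, and put $\mu'=P_\#\mu$.

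We have $\langle x,y\rangle=\langle Px,y\rangle$ for $y\in E$. So by (2), $\pi_\varepsilon^x$ is the conditional law at $Px$ of the optimal plan for $(\mu',\nu)$. The same holds at $\varepsilon=0$ when $\mu$ has a density. Indeed, $\mu'$ then has a density on $E$, and its Brenier map composed with $P$ is the gradient of a convex function.

The measure $\mu'$ is log-concave of dimension at most $d_\nu$, and the projected samples span its affine hull. Apply Theorem 11 to $\mu'$ and to $\nu$, each within its own hull, to obtain $\tilde\mu$ and $\tilde\nu$. (If $\mu'$ is a point mass, take $\tilde\mu=\mu'$.) Both estimates succeed with probability at least $1-2n^{-1/3}\ge1-n^{-1/4}$.

Let $\tilde\pi_\varepsilon^x$ be the conditional law at $Px$ of the optimal plan for $(\tilde\mu,\tilde\nu)$. Theorem 8, applied in $E$ with $A=\frac t2\Sigma_\nu^{-1}$, gives
$$\int W^2_{2,\Sigma_\nu^{-1}}(\tilde\pi_\varepsilon^x,\pi_\varepsilon^x)\,d\mu\le\frac8t\cdot Ct^{4/3}d_\nu$$
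for all $\varepsilon$ at once. Take $t=c\delta^3$. The bound on the maps follows from Jensen's inequality. ∎

*Proof of Theorem 3.* The samples reveal which hull has the smaller dimension, so assume $d=d_\nu$ and keep the notation above. Projecting and lifting couplings shows that $\Gamma_\varepsilon(\mu,\nu)=\Gamma_\varepsilon(\mu',\nu)$. By (F1),
$$W_2^2(\mu',\tilde\mu)\le Ct^{1/3}d\,\|\Sigma_\mu\|,\qquad W_2^2(\nu,\tilde\nu)\le Ct^{1/3}d\,\|\Sigma_\nu\|.$$
Also $\operatorname{tr}\Sigma_{\mu'}\le d\|\Sigma_\mu\|$ and $\operatorname{tr}\Sigma_{\tilde\nu}\le Cd\|\Sigma_\nu\|$. Put $\tilde\Gamma_\varepsilon=\Gamma_\varepsilon(\tilde\mu,\tilde\nu)$, apply (3) twice, and take $t=c\delta^6$. ∎

### 5.2 Approximation by well-conditioned measures

We construct $q$ by smoothing $\mu$ and then multiplying by a Gaussian factor. The two steps are controlled by the following lemmas.

**Lemma 13** (Smoothing). *Let $X$ have an isotropic log-concave density $f$ on $\mathbb R^d$. Let $\lambda\in(0,\frac12]$ and $\tau=c\lambda^{9/2}$. Then the density $f_1$ of $(X+\tau Z)/(1-\lambda)$ satisfies $f\le e^{C\lambda d}f_1$.*

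**Lemma 14** (Tilting). *If $X$ is isotropic and log-concave on $\mathbb R^d$, and $t\in(0,1]$, then*
$$\log\mathbb E\,e^{-t|X|^2/2}\le-td/2+Ct^{4/3}d.$$

*Proof of Proposition 12.* Take $\lambda=t^{4/3}/2$ in Lemma 13, and set $q=f_1e^{-t|x|^2/2}/z$, where $z$ is the normalizing constant. The density $f_1$ is log-concave. Since it is a Gaussian convolution, $-\nabla^2\log f_1\preceq\tau^{-2}I$. This gives the Hessian bounds.

Next, $f_1$ is the law of an isotropic log-concave vector multiplied by $\sqrt{1+\tau^2}/(1-\lambda)\ge1$. Lemma 14 therefore gives $\log z\le-td/2+Ct^{4/3}d$. Hence
$$\mathrm{KL}(\mu\|q)=\int f\log\frac f{f_1}+\frac{td}2+\log z\le Ct^{4/3}d.$$
The Wasserstein bound follows from (F1). ∎

Lemma 13 is proved in Appendix A.

*Proof of Lemma 14.* By approximation, we may assume that the law $\mu$ of $X$ has compact support. Let $z=\mathbb Ee^{-t|X|^2/2}$ and $\rho=z^{-1}e^{-t|x|^2/2}\mu$. Define $\eta$ and $m$ by $\mathrm{KL}(\rho\|\mu)=\eta d$ and $\int|x|^2d\rho=md$. Then
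$$\log z=-tmd/2-\eta d.\tag{6}$$
Jensen's inequality gives $\log z\ge-td/2$, so $0<\eta\le\frac12$. We will show that $m\ge1-C\eta^{1/4}$.

Let $\mu_s$ and $\rho_s$ be the laws of $\sqrt sX+Z$ for $X\sim\mu$ and $X\sim\rho$. With $A_s$ as in (F4), we have the standard identities [GSV05, KL25]
$$\frac d{ds}h(\mu_s)=\frac12\mathbb E\operatorname{tr}A_s,\qquad\frac d{ds}\mathbb E\operatorname{tr}A_s=-\mathbb E\operatorname{tr}A_s^2.$$
Since $A_0=I$, (F4) gives $h(\mu_s)\ge h(\gamma_d)+sd/2-Cs^2d$.

Write $\mu_s=e^{-U}$. Data processing gives $\mathrm{KL}(\rho_s\|\mu_s)\le\eta d$. By the Donsker–Varadhan inequality and (F5), for all $\lambda>0$,
$$\lambda\Big(h(\mu_s)-\int U\,d\rho_s\Big)\le\eta d+\lambda^2d/2.$$
Taking $\lambda=\sqrt{2\eta}$ yields
$$h(\rho_s)=\int U\,d\rho_s-\mathrm{KL}(\rho_s\|\mu_s)\ge h(\mu_s)-3\sqrt\eta\,d.$$

On the other hand, Gaussians maximize entropy for a given second moment, so $h(\rho_s)\le h(\gamma_d)+smd/2$. Combining the three bounds, $m\ge1-Cs-6\sqrt\eta/s$. The claim follows with $s=\eta^{1/4}$.

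Finally, (6) gives $\log z\le-td/2+(Ct\eta^{1/4}-\eta)d$, and the last term is at most $Ct^{4/3}d$. ∎

### 5.3 Density estimation

*Proof of Theorem 11.* Put $w=t^{14}$, and let $\Lambda=Ct^{-12}$ be the upper Hessian bound in Proposition 12.

**A finite list of candidates.** Apply Proposition 12 with parameter $w^6$, followed by (F2). Every isotropic log-concave measure is then within $Cw\sqrt d$ in $W_2$ of a measure $\Phi_\#\gamma_d$, where $\Phi$ is $w^{-3}$-Lipschitz and $\int|\Phi|^2d\gamma_d\le Cd$. Use Lemma 9 with $r^2=Cw^{-6}d$ and $k=\lceil w^{-8}\rceil$. It partitions the isotropic log-concave measures into cells of $W_2$-diameter at most $Cw\sqrt d$.

By (F3) and the Gaussian upper bound on entropy, these measures have entropies in $[-Cd,Cd]$. Refine the partition so that the entropy varies by at most $wd$ on each cell. The number $M$ of cells satisfies $\log(2M)\le(d+1)^{Cw^{-8}}$.

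Pick a measure $\mu_j$ in each cell. Let $q_j=e^{-V_j}$ be its approximation from Proposition 12, now with parameter $t$. Since $\int\nabla V_j\,dq_j=0$ and $\int|x|^2dq_j\le Cd$,
$$|\nabla V_j(x)|\le\Lambda(|x|+C\sqrt d).\tag{7}$$

**Whitening.** Use half of the sample to compute the empirical mean $\hat m$ and covariance $\hat\Sigma$. Log-concave measures have fourth moments bounded in terms of their second moments. So by Chebyshev's inequality, with probability at least $1-Cd^2/(nw^2)$,
$$|\hat m-\mathbb EX|_{\Sigma_\mu^{-1}}+\|\Sigma_\mu^{-1/2}\hat\Sigma\Sigma_\mu^{-1/2}-I\|\le w.$$
Condition on the first half of the sample, assume this event, and let $\mu'$ be the law of $\hat\Sigma^{-1/2}(X-\hat m)$. It is within $Cw\sqrt d$ in $W_2$, and within $Cwd$ in entropy, of an isotropic log-concave measure. The same then holds with some $\mu_j$ in place of that measure. For this $j$, (7) gives
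$$\mathrm{KL}(\mu'\|q_j)=\mathrm{KL}(\mu_j\|q_j)+h(\mu_j)-h(\mu')+\int V_j\,d(\mu'-\mu_j)\le Ct^{4/3}d+C\Lambda wd\le Ct^{4/3}d.$$

**Selection.** Let $\hat\mu'$ be the empirical measure of the whitened second half of the sample, and let $\hat\jmath$ minimize $\int V_j\,d\hat\mu'$. Then
$$\mathrm{KL}(\mu'\|q_{\hat\jmath})\le\min_j\mathrm{KL}(\mu'\|q_j)+2R,\qquad R:=\max_j\Big|\int V_j\,d(\hat\mu'-\mu')\Big|.$$
By (7), the functions $V_j-V_j(0)$ have the common envelope $C\Lambda(|x|^2+d)$, whose $L^2(\mu')$ norm is at most $C\Lambda d$. Symmetrization and the maximal inequality for Rademacher sums give $\mathbb ER\le C\Lambda d\sqrt{\log(2M)/n}$.

By Markov's inequality, $R\le t^2d$ except with probability $Ct^{-14}\sqrt{\log(2M)/n}$. The two failure probabilities sum to at most $n^{-1/3}$ if the constant in the assumption on $n$ is large enough.

Let $\tilde\mu$ be the image of $q_{\hat\jmath}$ under $x\mapsto\hat m+\hat\Sigma^{1/2}x$. The KL bound is invariant under this map, and $\tilde\mu$ is strongly log-concave with matrix $t\hat\Sigma^{-1}\succeq\frac t2\Sigma_\mu^{-1}$. ∎

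## 6 Proofs of the sharp rates

### 6.1 Upper bounds

One use of Lemma 9 covers $\mathcal P_\kappa$ with squared error $d/k$. To reach $d/k^3$, we show that nearby measures are related by maps of small Sobolev norm, and then apply Lemma 9 repeatedly within cells.

**Lemma 15.** *Let $\mu_0,\mu_1\in\mathcal P_\kappa$, and let $\mathrm{id}+v$ be the Brenier map from $\mu_0$ to $\mu_1$. Then*
$$\int(|v|^2+\|\nabla v\|_{\rm HS}^2)\,d\mu_0\le C\,\mathrm{KL}(\mu_1\|\mu_0)\le C\,d^{1/3}\,W_2(\mu_0,\mu_1)^{4/3}.$$

**Lemma 16.** *For every integer $k\ge1$, the class $\mathcal P_\kappa$ can be partitioned into at most $\exp(C(d+1)^{2k+1})$ cells of $W_2$-diameter at most $C\sqrt{d/k^3}$.*

*Proof of the upper bounds in Theorem 6.* Let $k=\lfloor\log n/(6\log d)\rfloor$. If $k=0$, constant estimators have risk $O(d)$, which suffices. Otherwise $(d+1)^{2k+1}\le n$. Choose one measure in each cell of Lemma 16, and apply Lemma 10 to half of each sample. This gives $\tilde\mu,\tilde\nu\in\mathcal P_\kappa$ with expected squared $W_1$ errors at most $C(d/k^3+1)$.

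On $\mathcal P_\kappa$ we have $W_2\le2W_1+3$. To see this, condition a $W_1$-optimal coupling on the event $|X-Y|\le2W_1$, which has probability at least $\frac12$. The new marginals have densities at most $2$ with respect to the old ones. By (F1), each marginal moves by at most $\sqrt{2\log2}$ in $W_2$.

Since $k^3\le d$, it follows that
$$\mathbb E\big[W_2^2(\tilde\mu,\mu)+W_2^2(\tilde\nu,\nu)\big]\le Cd/k^3.\tag{8}$$

For maps and values we use the stability argument of [MBNW24]. Let $\tilde T=\nabla\varphi$ be the Brenier map from $\tilde\mu$ to $\tilde\nu$. By (F2), both $\tilde T$ and its inverse are $\sqrt\kappa$-Lipschitz. Therefore
$$\Delta(x,y):=\varphi(x)+\varphi^*(y)-\langle x,y\rangle\asymp|y-\tilde T(x)|^2.$$
The plan $\pi_0$ minimizes $\int\Delta\,d\pi$ over $\Pi(\mu,\nu)$. Compare it with the coupling obtained by gluing the optimal couplings along $\mu\to\tilde\mu\to\tilde\nu\to\nu$. This gives
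$$c\,\|\tilde T-T_0\|_{L^2(\mu)}^2\le\int\Delta\,d\pi_0\le C\big(W_2^2(\tilde\mu,\mu)+W_2^2(\tilde\nu,\nu)\big),$$
and the map bound follows from (8).

For the value, use the identity
$$W_2^2(\mu,\nu)=\int(|x|^2-2\varphi)\,d\mu+\int(|y|^2-2\varphi^*)\,d\nu+2\int\Delta\,d\pi_0.$$
Estimate the first two integrals by averaging over the unused samples, and drop the third. The gradients of the two integrands have squared $L^2$ norms at most $Cd$. By the Poincaré inequality, the averages have variance at most $Cd/n\le C$. The total risk is at most $Cd/k^3$. ∎

*Proof of Lemma 15.* Write $\mu_i=e^{-V_i}$. The first inequality is the transport proof of Talagrand's inequality [CE02], with the remainder retained. By (F2), the eigenvalues of $I+\nabla v$ lie in $[\kappa^{-1/2},\kappa^{1/2}]$. Changing variables, using the strong convexity of $V_0$, and integrating by parts,
$$\begin{aligned}\mathrm{KL}(\mu_1\|\mu_0)&=\int\big[V_0(x+v)-V_0(x)-\log\det(I+\nabla v)\big]d\mu_0\\&\ge\int\big[\tfrac12|v|^2+\operatorname{tr}\nabla v-\log\det(I+\nabla v)\big]d\mu_0\\&\ge c\int(|v|^2+\|\nabla v\|_{\rm HS}^2)\,d\mu_0.\end{aligned}$$

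For the second inequality, put $u=V_1-V_0$, so that $\|\nabla^2u\|\le\kappa$. Let $\mu_s\propto e^{-V_s}$ with $V_s=V_0+su$, and let $\omega=W_2(\mu_0,\mu_1)$. Define
$$J:=\mathrm{KL}(\mu_0\|\mu_1)+\mathrm{KL}(\mu_1\|\mu_0)=\int u\,d(\mu_0-\mu_1)=\int_0^1\mathrm{Var}_{\mu_s}(u)\,ds.$$
Choose $s\in[0,1]$ with $\mathrm{Var}_{\mu_s}(u)\le J$. The same identity for the pair $(\mu_0,\mu_s)$ gives $\mathrm{KL}(\mu_0\|\mu_s)\le J$. Hence $W_2^2(\mu_0,\mu_s)\le2J$ by (F1).

Let $g=\|\nabla u\|_{L^2(\mu_s)}$ and $\mathcal Lu=\operatorname{tr}\nabla^2u-\langle\nabla V_s,\nabla u\rangle$. Bochner's formula extends to $C^{1,1}$ functions by mollification, and gives
$$\int(\mathcal Lu)^2d\mu_s=\int\big(\|\nabla^2u\|_{\rm HS}^2+\langle\nabla^2V_s\nabla u,\nabla u\rangle\big)d\mu_s\le\kappa^2d+\kappa g^2.$$
We have $g^2=-\int(u-\int u\,d\mu_s)\,\mathcal Lu\,d\mu_s$. By Cauchy–Schwarz, $g^4\le J(\kappa^2d+\kappa g^2)$, and so $g\le C((Jd)^{1/4}+J^{1/2})$.

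Since $\nabla u$ is $\kappa$-Lipschitz, $\|\nabla u\|_{L^2(\mu_0)}\le g+\kappa\sqrt{2J}$. Taylor expansion along the optimal coupling of $\mu_0$ and $\mu_1$ now gives
$$J\le\|\nabla u\|_{L^2(\mu_0)}\,\omega+\tfrac\kappa2\omega^2\le C\big((Jd)^{1/4}\omega+J^{1/2}\omega+\omega^2\big).$$
Thus $J\le C(d^{1/3}\omega^{4/3}+\omega^2)$. The lemma follows because $\omega^2\le8d$. ∎

*Proof of Lemma 16.* Consider a subset of $\mathcal P_\kappa$ of $W_2$-diameter at most $w\sqrt d$, and fix an element $\mu_0$. Write each element as $(\mathrm{id}+v)_\#\mu_0$, using its Brenier map. The $W_2$ distance between two elements is at most the $L^2(\mu_0)$ distance between their maps.

By Lemma 15, we may apply Lemma 9 with $\rho=\mu_0$ and $r^2=Cw^{4/3}d$. It splits the subset into at most $\exp(Cd(d+1)^k\log(k+1))$ cells of diameter at most $w'\sqrt d$, where
$$w'=C_0\,w^{2/3}k^{-1/2}.$$
We have $w'\le w/2$ as long as $w\ge(2C_0)^3k^{-3/2}$. Starting from $w=\sqrt8$, we fall below this threshold after $C\log(k+1)$ rounds. The logarithm of the final number of cells is at most $Cd(d+1)^k\log^2(k+1)\le C(d+1)^{2k+1}$. ∎

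### 6.2 Lower bounds

We construct a random element of $\mathcal P_\kappa$ that is far from a fixed Gaussian but cannot be distinguished from it. Assume $d=2m$; for odd $d$, append an independent Gaussian coordinate. Put
$$k=\lceil8\log n/\log d\rceil,\qquad\beta=c_1/k,$$
where $c_1=c_1(\kappa)$ is small. All $o(1)$ terms refer to $d\to\infty$, uniformly over the stated range of $n$.

Let $\Xi$ be an $m\times m^k$ array of independent standard Gaussians, and define
$$F(a)=\Xi\big[(a/|a|)^{\otimes k}\big]\in\mathbb R^m,\qquad a\in\mathbb R^m\setminus\{0\}.$$
The coordinates of $F$ are independent Gaussian fields with covariance $\langle a/|a|,a'/|a'|\rangle^k$.

**Lemma 17.** *There is a $C^{1,1}$ map $\bar F:\mathbb R^m\to\mathbb R^m$, determined by $F$, such that*
$$\|\nabla^j\bar F\|\le C\sqrt m\,(k/m)^{j/2},\qquad j=0,1,2,\tag{9}$$
*and $\mathbb P(\bar F(a)\ne F(a))\le e^{-m}$ whenever $|a|\ge\sqrt m/2$. The constant $C$ is universal.*

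*Proof of the lower bounds in Theorem 6.* Let $Q_0=N(0,I_m)\otimes N(0,(1+\beta^2)I_m)$. Let $P_F$ be the law of $(A,Z+\beta\bar F(A))$ given $F$, where $A\sim\gamma_m$.

**Well-conditioned alternatives.** Fix a smooth function $\zeta$ with values in $[0,1]$, equal to $1$ on $[0,4]$ and to $0$ on $[5,\infty)$. Define
$$H(a,b)=\zeta(|b|/\sqrt m)\,\langle b,\bar F(a)\rangle,\qquad Q_F\propto\exp\Big(-\tfrac12|a|^2-\tfrac12|b|^2+\beta H(a,b)-\tfrac{\beta^2}2|\bar F(a)|^2\Big).$$
By (9),
$$|H|\le Cm,\qquad|\nabla H|\le C\sqrt{mk},\qquad\|\nabla^2H\|+\|\nabla^2|\bar F|^2\|\le Ck.$$
So the Hessian of $-\log Q_F$ is within $Cc_1$ of the identity.

After multiplication by $(2\pi)^{-m}$, the displayed exponential equals the density of $P_F$ on $\{|b|\le4\sqrt m\}$. Outside this set, both are at most $(2\pi)^{-m}e^{-|a|^2/2-0.45|b|^2}$ if $c_1$ is small. Hence $\mathrm{TV}(P_F,Q_F)\le Ce^{-m}$, and $Q_F$ has second moment at most $2d$.

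For small $c_1$, a dilation by $\kappa^{-1/4}$ therefore puts $Q_0$ and every $Q_F$ in $\mathcal P_\kappa$. It changes distances by a constant factor, so we ignore it.

**Separation.** By symmetry in $b$, $\int H\,dQ_0=0$. The tail bound above gives
$$\int H\,dQ_F=\beta\int|\bar F|^2d\gamma_m+O(me^{-cm}).$$
For each $a\ne0$, the variable $|F(a)|^2$ is $\chi^2_m$. By Lemma 17 and Markov's inequality, $\int|\bar F|^2d\gamma_m\ge m/4$ with probability $1-o(1)$. On that event,
$$W_2(Q_F,Q_0)\ge W_1(Q_F,Q_0)\ge\frac{\beta m/8}{C\sqrt{mk}}\ge c\sqrt{d/k^3}.\tag{10}$$

**Indistinguishability.** Draw $F$, and then $n$ samples from $Q_F$. At a cost of $Cne^{-cm}=o(1)$ in total variation, we may replace these samples by $(A_i,Z_i+\beta F(A_i))$ for $i\le n$.

Condition on the $A_i$ and average over $F$. For each of the $m$ coordinates of the second component, the vector of its $n$ observed values has law $N(0,(1+\beta^2)I_n+\beta^2R)$, and these $m$ vectors are independent. Here $R$ has zero diagonal and off-diagonal entries $\langle A_i/|A_i|,A_j/|A_j|\rangle^k$. Under $Q_0$, the same description holds with $R=0$.

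Since $I+R\succeq0$, the eigenvalues of $\beta^2R/(1+\beta^2)$ are at least $-\frac12$. On this range $\lambda-\log(1+\lambda)\le\lambda^2$. So the KL divergence from $Q_0^{\otimes n}$ is at most
$$m\,\mathbb E\|R\|_{\rm HS}^2\le mn^2(2k/m)^k\le mn^2d^{-k/2}\le1/n.$$
We used the moments of a coordinate of a uniform unit vector, the bound $2k/m\le d^{-1/2}$ for large $d$, and $m\le n$. Thus $\mathrm{TV}(\mathbb E\,Q_F^{\otimes n},Q_0^{\otimes n})=o(1)$.

**Conclusion.** Take $\mu=Q_0$, and test $\nu=Q_0$ against $\nu=Q_F$. The quantity
$$W_2^2(\mu,\nu)=\|T_0-\mathrm{id}\|^2_{L^2(\mu)}$$
is zero under the first hypothesis. By (10), it is at least $cd/k^3$ with probability $1-o(1)$ under the second. Estimators yield tests by thresholding $\tilde S$, $\|\tilde T-\mathrm{id}\|_{L^2(\mu)}$ or $W_2(\tilde\nu,Q_0)$. The two error probabilities of any test sum to at least $1-o(1)$. So, under one of the hypotheses, each estimator has loss at least $c'd/k^3$ with probability at least $\frac12-o(1)$. ∎

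*Proof of Lemma 17.* Put $r=\frac18\sqrt{m/k}$. Call $a$ good if $|a|\ge\sqrt m/2$ and $F$ satisfies (9) on the ball $B(a,r)$, with a large universal constant. We first show that each fixed $a$ with $|a|\ge\sqrt m/2$ is good with probability at least $1-e^{-m}$.

By rotation invariance, take $a=|a|e_1$. Write $a'\in B(a,r)$ as $a_1'(e_1+w/\sqrt k)$ with $w\perp e_1$. Then $|w|\le\frac12$. The first two derivatives of $a'\mapsto w$ are bounded by $C\sqrt{k/m}$ and $Ck/m$. Expanding the tensor power gives
$$F(a')=\Big(1+\frac{|w|^2}k\Big)^{-k/2}\sum_{j=0}^k\sqrt{\binom kjk^{-j}}\;\Xi_j[w^{\otimes j}],$$
where $\Xi_j$ is a standard Gaussian array of order $j+1$ with sides at most $m$.

A union bound over $\frac1{2(j+1)}$-nets of the $j+1$ unit spheres gives $\|\Xi_j\|\le C(j+1)\sqrt m$, except with probability $e^{-(j+2)m}$. Moreover $\binom kjk^{-j}\le1/j!$, and the prefactor has bounded derivatives up to order two. So $F$ and its first two derivatives in $w$ are at most $C\sqrt m$. The chain rule proves the claim.

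Let $g$ be the minimum of $r$ and the distance to the good set. The Lasry–Lions regularization [LL86] gives a $1$-Lipschitz function $g_1\in C^{1,1}$ with $|g_1-g|\le r/10$ and $\|\nabla^2g_1\|\le C/r$, with constants independent of the dimension. Let $\theta$ be a smooth cutoff equal to $1$ on $(-\infty,0.1]$ and to $0$ on $[0.4,\infty)$. Put $\chi=\theta(g_1/r)$.

Then $\chi=1$ on the good set, $\chi=0$ at distance $r/2$ or more from it, and $\|\nabla^j\chi\|\le Cr^{-j}$ for $j\le2$. By the product rule, $\bar F=\chi F$ satisfies (9). ∎

## A Deferred proof: the smoothing lemma

We write $|K|$ for the volume of $K$, and quote two further facts.

**(F6)** Ball's body [BGVV14, §§2.2, 2.5]. Let $f$ be an isotropic log-concave density on $\mathbb R^d$. Then $\|f\|_\infty\le e^df(0)$. The set
$$K=\Big\{x:(d+1)\int_0^\infty r^df(rx)\,dr\ge f(0)\Big\}$$
is a centered convex body, and its uniform measure has covariance at least $cI$.

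**(F7)** Pisier's ellipsoid [Pis89, Ch. 7]. For every symmetric convex body $K_0\subset\mathbb R^d$ there is a centered ellipsoid $\mathcal E$ such that, for all $r\ge1$, $K_0$ is covered by $e^{Cd/r}$ translates of $r\mathcal E$, and $\mathcal E$ is covered by $e^{Cd/r}$ translates of $rK_0$.

The next lemma combines (F7) with lower bounds on the volumes of projections, in the manner of [GM14]. Its first step adapts an inequality of V. Milman and Pajor [MP00].

**Lemma 18.** *Let $K\subset\mathbb R^d$ be a centered convex body whose uniform measure has covariance at least $cI$. Then $\gamma_d(C\lambda^{-7/2}K)\ge e^{-C\lambda d}$ for all $\lambda\in(0,\frac12]$.*

*Proof.* The statement for a Cartesian power of $K$ implies it for $K$, so assume $\lambda d\ge1$. Let $U,U'$ be independent and uniform on $K$, and put $K_0=K\cap(-K)$.

For $r\ge1$, the vector $(U+rU')/(1+r)$ is centered, log-concave and supported in $K$. Its entropy is at most $\log|K|$, so by Jensen's inequality its density at $0$ is at least $1/|K|$. That density equals $(1+1/r)^d|K\cap(-rK)|/|K|^2$. Therefore
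$$\mathbb P(U\in rK_0)\ge e^{-d/r}.$$

Let $\mathcal E$ be the ellipsoid given by (F7) for $K_0$, with semi-axes $\alpha_1\le\dots\le\alpha_d$. Fix $j\le d$ and take $r=d/j$. Some translate of $r^2\mathcal E$ then contains $U$ with probability at least $e^{-Cj}$. Project onto the span of the $j$ shortest axes. By (F3), the projection of $U$ has density at most $C^j$. The unit ball of $\mathbb R^j$ has volume at most $(C/\sqrt j)^j$. Hence $e^{-Cj}\le(Cr^2\alpha_j/\sqrt j)^j$, that is,
$$\alpha_j\ge c\sqrt d\,(j/d)^{5/2}.$$

Put $k=\lceil\lambda d\rceil$ and $R=C\lambda^{-5/2}$, so that $R\alpha_j\ge2\sqrt d\,(j/k)^{5/2}$ for all $j$. In the coordinates given by the axes, $Z\in R\mathcal E$ as soon as
$$|Z_j|\le(j/k)^{5/2}\ \text{ for all }j\le k,\qquad\sum_{j>k}Z_j^2\le2d.$$
This event has probability at least $\frac12c^k(k!/k^k)^{5/2}\ge e^{-C\lambda d}$.

By (F7), $R\mathcal E$ is covered by $e^{C\lambda d}$ translates of $R\lambda^{-1}K_0$. By Anderson's inequality, no translate has larger Gaussian measure than $R\lambda^{-1}K_0$ itself. ∎

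*Proof of Lemma 13.* Let $K$ be as in (F6). We claim that $f\ge e^{-d}f(0)$ on $K/10$. Suppose instead that $x\in K$ and $f(x/10)<e^{-d}f(0)$. Log-concavity gives $f(rx)\le e^{-10dr}f(0)$ for $r\ge\frac1{10}$. Using $f\le e^df(0)$ for smaller $r$, we get
$$\frac{d+1}{f(0)}\int_0^\infty r^df(rx)\,dr\le\frac{e^d}{10^{d+1}}+\frac{(d+1)!}{(10d)^{d+1}}<1.$$
This contradicts $x\in K$. Thus $f\ge e^{-2d}\|f\|_\infty$ on $K/10$.

By Lemma 18 and the choice $\tau=c\lambda^{9/2}$, the event $\tau Z/\lambda\in K/10$ has probability at least $e^{-C\lambda d}$. On this event, for every $x$,
$$f((1-\lambda)x+\tau Z)\ge f(x)^{1-\lambda}f(\tau Z/\lambda)^\lambda\ge e^{-2\lambda d}f(x).$$
Therefore $f_1(x)=(1-\lambda)^d\,\mathbb Ef((1-\lambda)x+\tau Z)\ge e^{-C\lambda d}f(x)$. ∎
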